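# Subsequences of Walsh–Fourier partial sums: the exact range of the convergence criterion and the size of the maximal operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weisz, Xie and Yang characterized the sequences along which the Walsh–Fourier partial sums of every integrable function converge almost everywhere. We prove that their criterion governs an Orlicz class $\varphi(L)$ if and only if $\liminf_{u\to\infty}\varphi(u)/(u\log\log u)=0$. We also replace their weak type bound $K+\sqrt N$ by the optimal bound $K+\log(N+2)$. Along every sequence of polynomial growth we obtain everywhere divergence in $\varphi(L)$ for $\varphi(u)=o(u\log^{3/4}u)$. For the full sequence, this improves Bochkarev's exponent $1/2$. In the other direction, we show that the Hardy-type estimate $s_n(f)=o(\log n)$ is not sharp for the Walsh system.

## 1. Introduction

The Walsh–Fourier partial sums $s_n(f)$ converge almost everywhere for $f\in L_p$, $p>1$, by the theorems of Billard and Sjölin, but they may diverge everywhere for $f\in L_1$; see [SWS]. Konyagin [K06, Problem 3.3] asked which subsequences converge almost everywhere for all $f\in L_1$. Weisz, Xie and Yang [WXY] recently answered this with a counting condition $\mathcal W_K(F)<\infty$ on the set $F$ of indices. They bounded the weak type constant of the maximal operator by $C(K+\mathcal W_K(F)^{1/2})$, and they obtained everywhere divergence in $L_1$ when the condition fails. Their theorem suggests the following problem.

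**Problem 1.1.** For which Orlicz classes does the same criterion hold? How large is the maximal operator?

Several related results are known. Every subsequence of trigonometric partial sums admits everywhere divergence in $\varphi(L)$ if $\varphi(u)=o(u\log\log u)$ [K05]. Goginava and Oniani [GO] obtained Orlicz divergence results for Walsh subsequences with nested spectra. Lacunary Walsh subsequences converge in classes slightly smaller than $L\log\log L$ [DL, DP].

For the full sequence, Bochkarev [B] proved everywhere divergence for $\varphi(u)=o(u\sqrt{\log u})$, and Gabdullin [G] has just reached the same threshold for trigonometric series. Hardy's estimate $o(\log n)$ for the growth of the partial sums of an integrable function holds almost everywhere in both systems. In the trigonometric case Hardy conjectured that it is sharp, while Konyagin [K06, Conjecture 2.3] conjectured the bound $o(\sqrt{\log n})$; see [G, M].

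In this paper we answer the first question of Problem 1.1 completely, and we find the best upper bound in terms of $K$ and $\mathcal W_K(F)$. One would like this bound to be an equivalence for every $F$. We disprove this by showing that
$$(\log N)^{3/4}\lesssim\Big\|\sup_{n\le N}|s_n|\Big\|_{(1,1)}\lesssim\frac{\log N}{(\log\log N)^{1/54}} .$$
We deduce that the Walsh analogues of both conjectures are false. We do not determine the exact order between these bounds, and we claim nothing for trigonometric series.

Section 2 lists the tools and Section 3 states the results. Sections 4 and 5 contain the general upper estimate and the lower estimates. Section 6 treats divergence, and Section 7 the upper estimate for the full sequence. Section 8 gives the growth estimate and an example for $L\log\log L$.

Logarithms are to base two, $\lambda$ is Lebesgue measure on $[0,1)$, and functions are real. The constants in $\lesssim$ are absolute.

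## 2. Preliminaries

In this section, we fix notation and state the results that we use without proof.

### 2.1. The Walsh–Paley system

Write $x=\sum x_l2^{-l-1}$, $n=\sum n_l2^l$, $r_l(x)=(-1)^{x_l}$ and $w_n=\prod r_l^{n_l}$. We identify strings of digits with vectors over $\mathbb F_2$, so that $w_\xi(z)=(-1)^{\xi\cdot z}$. Let $\mathcal F_k$ be generated by $x_0,\dots,x_{k-1}$, and let $E_k$ be the corresponding conditional expectation. Put $d_{k+1}=E_{k+1}-E_k$, $M(h)=\sup_kE_k|h|$ and $V(n)=\sum_{l\ge0}|n_l-n_{l-1}|$, where $n_{-1}=0$.

The following identities are standard [SWS]:
$$s_n(h)=w_n\sum_ln_ld_{l+1}(hw_n)=w_n\sum_l(n_{l-1}-n_l)E_l(hw_n),\tag{2.1}$$
$$s_{2^kq+a}(h)=s_{2^kq}(h)+w_{2^kq}\,s_a\big(E_k(hw_{2^kq})\big)\qquad(0\le a<2^k).\tag{2.2}$$
The operator $s_{2^kq}$ commutes with multiplication by $\mathcal F_k$-measurable functions. If $h$ is supported on dyadic intervals of length at least $2^{-k}$ that do not contain $x$, then (2.1) gives
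$$|s_n(h)(x)|\le V(n\bmod2^k)\,M(h)(x).\tag{2.3}$$

Put $s_*^F(f)=\sup_{n\in F}|s_n(f)|$, and let $\|\cdot\|_{(1,1)}$ denote the weak type $(1,1)$ constant. By (2.1) and Burkholder's inequalities for martingale transforms,
$$\|s_n\|_{(1,1)}\lesssim1,\qquad\|s_n(h)\|_p\le p\|h\|_p\quad(p\ge2).\tag{2.4}$$

For $A\ge\|f\|_1$, the set $\Omega=\{M(f)>A\}$ has measure at most $\|f\|_1/A$. Its maximal dyadic subintervals $I$ are the *stopping intervals*. We write $|I|=2^{-k_I}$. The averages satisfy $\langle|f|\rangle_I\le2A$, and $|f|\le A$ almost everywhere off $\Omega$.

### 2.2. Two quoted estimates

A *bitile* $P$ consists of a dyadic interval $I_P$ of length $2^{-l}$ and an interval $[2^{l+1}j,2^{l+1}(j+1))$, whose upper half is denoted by $\omega_P^+$. Put $w_P=2^{l/2}\mathbf 1_{I_P}w_{2^{l+1}j}$. The functions $w_P$ with $n\in\omega_P^+$ are orthonormal, and $s_n(g)=\sum_{n\in\omega_P^+}\langle g,w_P\rangle w_P$. The next statement combines the density lemma with the last lemma of [DL, Section 2].

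**Lemma 2.1.** Let $\mathbf P$ be a finite set of bitiles. Suppose that, for all $n$ and all dyadic $J$,
$$\sum_{P\in\mathbf P:\ I_P\subset J,\ n\in\omega_P^+}\langle g,w_P\rangle^2\le S^2|J|.$$
Then, for every measurable set $G$ and every measurable function $n(x)$,
$$\int_G\Big|\sum_{P\in\mathbf P:\ n(x)\in\omega_P^+}\langle g,w_P\rangle w_P(x)\Big|\,dx\lesssim\sum_{i\ge0}\min\big\{S\lambda(G),\,2^{-i/2}\lambda(G)^{1/2}\|g\|_2\big\}.$$

Ben-Sasson, Lovett and Ron-Zewi [BLR, main technical lemma] derived the following from the polynomial Freiman–Ruzsa conjecture. That conjecture is now a theorem of Gowers, Green, Manners and Tao [GGMT].

**Lemma 2.2.** If $A,B\subset\mathbb F_2^r$ and $|\mathbb E_{a\in A,b\in B}(-1)^{a\cdot b}|\ge2^{-\sqrt r}$, then $a\cdot b$ is constant on $A'\times B'$ for some $A'\subset A$ and $B'\subset B$ of relative densities at least $2^{-Cr/\log r}$. Here $C$ is absolute.

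## 3. The main results

In this section, we state the theorems and indicate how their proofs fit together. Throughout, $(\nu_j)$ is an increasing sequence of positive integers.

### 3.1. The criterion

**Definition 3.1** ([WXY]). For a set $F$ of nonnegative integers, let
$$\mathcal H_{k,K}(F)=\{\lfloor n/2^k\rfloor:\ n\in F,\ n\ge2^k,\ V(n\bmod2^k)>K\},\qquad\mathcal W_K(F)=\sup_k\#\mathcal H_{k,K}(F).$$

A *Young function* is an unbounded convex function $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$. We put $\varphi(L)=\{f:\int\varphi(|f|)<\infty\}$.

**Theorem 3.2.** For a Young function $\varphi$, the following are equivalent.

(i) $\liminf_{u\to\infty}\varphi(u)/(u\log\log u)=0$.

(ii) For every $F=\{\nu_j\}$, we have $s_{\nu_j}(f)\to f$ almost everywhere for all $f\in\varphi(L)$ if and only if $\mathcal W_K(F)<\infty$ for some $K$.

(iii) Whenever $F=\{\nu_j\}$ has $\mathcal W_K(F)=\infty$ for all $K$, some $f\in\varphi(L)$ satisfies $\limsup_j|s_{\nu_j}(f)(x)|=\infty$ for every $x$.

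The case $\varphi(u)=u$ is contained in [WXY, Theorems 3.2 and 3.6].

### 3.2. The weak type constant

**Theorem 3.3.** (i) If $K,N\ge1$ and $\mathcal W_K(F)\le N$, then
$$\|s_*^F\|_{(1,1)}\lesssim K+\log(N+2).$$
For all $K,N\ge1$, the reverse inequality holds for some $F$ with $\mathcal W_K(F)\le N$.

(ii) If $F\subset[0,2^n)$, $\#F\ge2^{\theta n}$ with $\theta>0$, and $n\ge n_0(\theta)$, then $\|s_*^F\|_{(1,1)}\ge c_\theta n^{3/4}$, where $c_\theta>0$.

(iii) If $F\subset[0,2^n)$ and $n\ge2$, then $\|s_*^F\|_{(1,1)}\lesssim n(\log n)^{-1/54}$.

For $F=[0,2^n)$, the number $\inf_K\big(K+\log(\mathcal W_K(F)+2)\big)$ is comparable to $n$. By (iii), it is therefore not equivalent to $\|s_*^F\|_{(1,1)}$.

*Proof of Theorem 3.2.* The implication (i)⇒(iii) is proved in Section 6. If $\mathcal W_K(F)<\infty$, then Theorem 3.3(i) and the density of the Walsh polynomials give convergence on $L_1\supset\varphi(L)$. Hence (iii)⇒(ii). If (i) fails, then $\varphi(L)\subset L\log\log L$, and Example 8.1 shows that (ii) fails. ∎

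### 3.3. Divergence and growth

**Theorem 3.4.** Suppose that $\#\{j:\nu_j\le N\}\ge N^\theta$ for some $\theta>0$ and infinitely many $N$. Let $\varphi$ be a Young function and let $\psi\ge1$ be nondecreasing, with
$$\varphi(N)\psi(N)=o(N\log^{3/4}N).$$
Then some $f\in\varphi(L)$ satisfies $\limsup_j|s_{\nu_j}(f)|/\psi(\nu_j)=\infty$ almost everywhere. If $\psi=1$, this can be achieved at every point.

This applies to the full sequence, the squares and the primes.

**Theorem 3.5.** For every $f\in L_1$, we have $s_N(f)=O\big(\log N\,(\log\log N)^{-1/60}\big)$ almost everywhere.

## 4. The sufficient estimate

In this section, we prove the upper bound in Theorem 3.3(i). We use the multifrequency decomposition of [NOT] in the form given in [WXY]. The gain comes from using the size of the good part together with its $L_2$ norm, as Do and Lacey [DL] did for lacunary sequences.

We may assume that $F$ is finite and that $G=\{s_*^F(f)>\varrho\}$ has positive measure. Take the stopping intervals for $A=2\|f\|_1/\lambda(G)$, so that $\lambda(G\setminus\Omega)\ge\lambda(G)/2$. Put
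$$Q_I=\{0\}\cup\mathcal H_{k_I,K}(F),\qquad p_{I,q}=\langle fw_{2^{k_I}q}\rangle_I\,w_{2^{k_I}q}\mathbf 1_I,\qquad g=f\mathbf 1_{\Omega^c}+\sum_I\sum_{q\in Q_I}p_{I,q}.$$
By orthogonality, $\|g\|_2^2\le2(N+1)A\|f\|_1=(N+1)A^2\lambda(G)$.

Let $\mathbf P$ consist of the bitiles with $I_P\not\subset\Omega$ and $\omega_P^+\cap F\ne\varnothing$. Fix $n$ and put $q_I=\lfloor n/2^{k_I}\rfloor$. Let $\Omega_n$ be the union of the intervals $I$ with $q_I\notin Q_I$, and let
$$g_n=f\mathbf 1_{\Omega^c}+\sum_{I:\ q_I\in Q_I}p_{I,q_I}.$$
If $P\in\mathbf P$ and $n\in\omega_P^+$, then every stopping interval meeting $I_P$ is a proper subinterval of it. So on each $I$ the function $w_P$ is a constant multiple of $w_{2^{k_I}q_I}$, and
$$\langle g,w_P\rangle=\langle g_n,w_P\rangle=\langle f-f\mathbf 1_{\Omega_n},w_P\rangle.\tag{4.1}$$
Since $|g_n|\le2A$, Bessel's inequality gives the hypothesis of Lemma 2.1 with $S=2A$.

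For $n\in F$, (4.1) also gives $s_n(f)=s_n(g)+s_n(f\mathbf 1_{\Omega_n})$ off $\Omega$. Each $I\subset\Omega_n$ satisfies $2^{k_I}\le n$ and $V(n\bmod2^{k_I})\le K$. By (2.3), the last term is at most $KA$ in modulus off $\Omega$. Integrating over $G\setminus\Omega$, we obtain
$$\varrho\lambda(G)\lesssim A\lambda(G)\Big(K+\sum_{i\ge0}\min\{1,2^{-i/2}\sqrt{N+1}\}\Big)\lesssim\big(K+\log(N+2)\big)\|f\|_1.\qquad∎$$

## 5. The necessary estimates

In this section, we construct polynomials with large partial sums and controlled supremum norm.

### 5.1. Two elementary lemmas

The first lemma removes the complete blocks in (2.2).

**Lemma 5.1.** Let $P$ be a Walsh polynomial with $E_k|P|\le1$, let $\Lambda\ge32$, and let $U\in\mathcal F_k$ have measure at least $2^{-7}$. Suppose that each $x\in U$ admits an index $2^kq+a\in F$, $a<2^k$, with $|s_a(E_k(Pw_{2^kq}))(x)|\ge\Lambda$. Then some Walsh polynomial $P'$ with $|P'|=|P|$ satisfies $\lambda\{s_*^F(P')\ge\Lambda/4\}\ge2^{-9}$.

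*Proof.* Let $\varepsilon$ take independent random signs on the atoms of $\mathcal F_k$. For $x\in U$, take its index $n=2^kq+a$ and put $p=E_k(Pw_{2^kq})$. The Dirichlet kernel of order $a$ is $\mathcal F_k$-measurable and has squared $L_2$ norm $a$. Hence $\mathbb E|s_a(\varepsilon p)(x)|^2\le a2^{-k}\le1$.

For some $\varepsilon$ we therefore have $|s_a(\varepsilon p)(x)|\le\Lambda/2$ on a subset of $U$ of measure at least $2^{-8}$. On this subset, (2.2) gives
$$|s_n(P)-\varepsilon s_n(\varepsilon P)|=|s_a(p)-\varepsilon s_a(\varepsilon p)|\ge\Lambda/2.$$
So one of $P$ and $\varepsilon P$ works. ∎

**Lemma 5.2.** Let $u$ be a binary string of length $d$, and let $0<\rho\le1$ with $\rho^d\ge3/4$. Put $h(u')=(-1)^m\rho^{d-m}$, where $m$ is the length of the longest common prefix of $u$ and $u'$. Let $M_i$ be the mean of $h$ over the strings that share their first $i$ digits with $u$. Then $(-1)^i(M_i-M_{i-1})\ge1/4$ for $1\le i\le d$.

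*Proof.* The numbers $\mu_i=(-1)^iM_i\in[-1,1]$ satisfy $\mu_d=1$ and $\mu_{i-1}=\frac12(\rho^{d-i+1}-\mu_i)$. Thus all $\mu_i\ge-1/8$, and $\mu_i+\mu_{i-1}=\frac12(\rho^{d-i+1}+\mu_i)\ge1/4$. ∎

### 5.2. The product construction

The product below is that of [WXY, Lemma 5.3]. Lemma 5.1 lets us keep track of its height.

**Lemma 5.3.** Let $d\ge256$, and suppose that $\mathcal H_{k,d}(F)$ contains $2^d$ linearly independent vectors. Then some Walsh polynomial $P$ satisfies
$$\|P\|_1=1,\qquad\|P\|_\infty\le2^{2^d},\qquad\lambda\{s_*^F(P)\ge d/32\}\ge2^{-9}.$$

*Proof.* Choose $2^kq_t+a_t\in F$, $1\le t\le2^d$, with independent $q_t$, with $a_t<2^k$, and with $V(a_t)>d$. For each $t$ select $d$ positions below $k$ at which the digits of $a_t$ read $1,0,1,\dots$, and choose a string $u_t$ of length $d$. Let $h_t$ be the function of Lemma 5.2, with $\rho=1$ and $u=u_t$, evaluated at the selected digits of $x$. Put $p_t=w_{a_t}h_t$.

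By (2.1), $|s_{a_t}(p_t)|\ge d/8$ on the set where the selected digits equal $u_t$. For random $u_t$, the union of these sets has expected measure at least $1-1/e$. Fix a choice for which it is that large.

The polynomial $P=\prod_t(1+w_{2^kq_t}p_t)$ satisfies $0\le P\le2^{2^d}$. Expanding and using linear independence gives $E_kP=1$ and $E_k(Pw_{2^kq_t})=p_t$. Now apply Lemma 5.1. ∎

*Proof of optimality in Theorem 3.3(i).* Let $F=\{2^{2d+i}+\sum_{l<d}4^l:\ 0\le i<2^d\}$. Then $\mathcal W_K(F)\le N$ if either $2d+2\le K$ or $2^d\le N$. For the largest such $d$, Lemma 5.3 gives $\|s_*^F\|_{(1,1)}\gtrsim d\gtrsim K+\log(N+2)$. If no $d\ge256$ is admissible, take $F=\{1\}$. ∎

### 5.3. The exponent 3/4

We first encode prefixes by sparse vectors, which produces $D$ martingale jumps with $O(D^2)$ digits. This device is familiar from the probabilistic rank of comparison [AW], and a similar encoding is used in [G]. We then spread each jump over $D$ digits by a majority function. This multiplies the total variation by $\sqrt D$ and keeps the number of digits $O(D^2)$.

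**Lemma 5.4.** For odd $D$ there is a map $z:\mathbb F_2^{D^2}\to\mathbb F_2^{8D^2}$ such that the functions $h_y(y')=(-1)^{z(y)\cdot z(y')}$ satisfy
$$S(y):=\sum_{l=1}^{D^2}|d_l(h_y)(y)|\ge D^{3/2}/12$$
for a proportion at least $2^{-7}$ of all $y$.

*Proof.* Divide $y$ into $D$ consecutive blocks of length $D$. Let $u_k=\pm1$ be the sign of the sum of the Rademacher functions of block $k$. Choose independent uniformly random maps $H_k:\{\pm1\}^k\to\{1,\dots,8D\}$. With $e_{k,i}$ denoting the standard basis, put
$$z(y)=\sum_{k=1}^De_{k,H_k(u_1,\dots,u_k)}.$$
If $u$ and $u'$ have longest common prefix of length $m$, then the mean of $h_y(y')$ over the maps is $(-1)^m\rho^{D-m}$, where $\rho=1-1/(4D)$.

Let $\Delta_k=(E_{kD}-E_{(k-1)D})(h_y)(y)$. It depends on $y$ only through $u$, and $|\Delta_k|\le1$. By Lemma 5.2, we can fix the maps so that $\mathbb E_y\sum_k|\Delta_k|\ge D/4$.

Inside block $k$, the martingale differences of $h_y$ at $y$ are $\pm\Delta_k$ times those of $u_k$. Hence $S=\sum_k|\Delta_k|\Gamma_k$, where $\Gamma_k=\sum_l|d_l(u_k)|$. The function $\Gamma_k$ depends only on block $k$ and is unchanged when all digits of that block are flipped. It is therefore independent of $u$. By the Khintchine and Cauchy–Schwarz inequalities, with $l$ running over block $k$,
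$$\mathbb E\Gamma_k\ge\sum_l\mathbb E(r_lu_k)=\mathbb E\Big|\sum_lr_l\Big|\ge\sqrt{D/2},\qquad\mathbb E\Gamma_k^2\le D.$$
Thus $\mathbb ES\ge D^{3/2}/(4\sqrt2)$ and $\|S\|_2\le D^{3/2}$. The Paley–Zygmund inequality finishes the proof. ∎

**Lemma 5.5.** Under the assumptions of Theorem 3.3(ii), some Walsh polynomial $P$ satisfies
$$\|P\|_1=1,\qquad\|P\|_\infty\le2^n,\qquad\lambda\{s_*^F(P)\ge c_\theta n^{3/4}\}\ge2^{-9}.$$

*Proof.* Put $\ell=\lfloor\theta n/60\rfloor$ and $N_k=\#\{\lfloor\nu/2^k\rfloor:\nu\in F\}$. The last multiple $k^*$ of $\ell$ with $N_{k^*}\ge2^{\theta n/3}$ satisfies $k^*\le n$ and $N_{k^*}\le2^{\theta n/2}$. Since $N_0\ge2^{\theta n}$, some positive multiple $k\le k^*$ of $\ell$ satisfies
$$N_k\ge2^{\theta n/3},\qquad N_{k-\ell}\ge2^{\theta\ell/2}N_k.$$

Write the elements of $F$ as $2^kq+2^{k-\ell}\alpha+a'$, with $\alpha<2^\ell$ and $a'<2^{k-\ell}$. Let $\mathcal A$ be the set of patterns $\alpha$ that occur with at least $2^{-\ell}N_k$ quotients $q$. The other patterns account for at most $N_k$ pairs $(q,\alpha)$, so $\#\mathcal A\ge2^{\theta\ell/2}-1$.

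By the Sauer–Shelah lemma, there is a set $\Pi$ of $D^2\le\ell$ positions in $[k-\ell,k)$, with $D$ odd and $D\ge c_\theta\sqrt n$, on which $\mathcal A$ realizes every binary string. Let $y(x)$ be the digits of $x$ in $\Pi$.

Choose a uniformly random affine map $\Phi:\mathbb F_2^n\to\mathbb F_2^\ell\times\mathbb F_2^{8D^2}$. Its values are pairwise independent. By Chebyshev's inequality, the images of the quotients belonging to a given $\alpha\in\mathcal A$ miss a given point with probability at most $2^{10\ell-\theta n/3}$. Since $2^{19\ell-\theta n/3}<1$, we can fix $\Phi$ with the following property: for all $\alpha\in\mathcal A$ and $\xi\in\mathbb F_2^{8D^2}$, some quotient $q$ belonging to $\alpha$ has $\Phi(q)=(\alpha,\xi)$.

Put $\zeta(x)=(x_{k-\ell},\dots,x_{k-1},z(y(x)))$, and write $\Phi(q)\cdot\zeta(x)=e(x)+q\cdot\tau(x)$. Define
$$P(x)=(-1)^{e(x)}2^n\,\mathbf 1\{(x_k,\dots,x_{k+n-1})=\tau(x)\}.$$
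Then $E_k|P|=1$ and $E_k(Pw_{2^kq})=(-1)^{\Phi(q)\cdot\zeta}$.

Fix $x$, and put $h=h_{y(x)}\circ y$. Choose $\alpha\in\mathcal A$ whose digit at $l\in\Pi$ is one exactly when $d_{l+1}(h)(x)>0$. Then choose $2^kq+a\in F$ with $a=2^{k-\ell}\alpha+a'$ and $\Phi(q)=(\alpha,z(y(x)))$. We have $w_aE_k(Pw_{2^kq})=w_{a'}h$, so (2.1) gives
$$|s_a(E_k(Pw_{2^kq}))(x)|=\Big|\sum_la_ld_{l+1}(w_{a'}h)(x)\Big|\ge\tfrac12S(y(x))-2.$$
Indeed, the terms with $l<k-\ell$ add up to at most one in modulus. The remaining terms give $\pm$ the sum of the positive differences of $h$ at $x$, and that sum is at least $S/2-1$. Lemmas 5.4 and 5.1 complete the proof. ∎

Theorem 3.3(ii) follows at once.

## 6. Divergence

In this section, we pass from polynomials to a single function. The exceptional set is treated as in [GO] and [WXY, Section 6.2].

Let $X$ be the closure of the Walsh polynomials in the norm $\|f\|_\varphi=\inf\{c>0:\int\varphi(|f|/c)\le1\}$. This Banach space is contained in $\varphi(L)$ and embeds continuously in $L_1$. By convexity,
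$$\|P\|_1=1,\quad\|P\|_\infty\le u\quad\Longrightarrow\quad\|P\|_\varphi\le\max\{1,\varphi(u)/u\}.\tag{6.1}$$

**Lemma 6.1.** Let $F$ be infinite, let $\psi\ge1$ be nondecreasing, and put $Tf=\sup_{n\in F}|s_n(f)|/\psi(n)$. Suppose that there are Walsh polynomials $P$ of arbitrarily small norm in $X$ with $\lambda\{TP\ge1\}\ge2^{-9}$. Then $Tf=\infty$ almost everywhere for some $f\in X$. If $\psi=1$, this can be achieved everywhere.

*Proof.* Fix $\delta>0$, and choose $m$ with $(1-2^{-9})^m\le\delta$. By averaging, there are $m$ dyadic translates $P_i$ of $P$ such that $\max_iTP_i\ge1$ outside a set of measure $\delta$. Let $Q=\sum c_iP_i$, with independent $c_i$ uniform on $[0,\delta^{-2}]$. At a point where some $TP_i\ge1$, the probability that $TQ\le1/\delta$ is at most $2\delta$. So there are polynomials $Q$ of arbitrarily small norm for which $Y=\{TQ\le1/\delta\}$ has measure at most $3\delta$.

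The function $TR$ is bounded for every polynomial $R$. Considering $R+Q$, we see that the open sets $\{f\in X:\lambda\{Tf>j\}>1-1/j\}$ are dense. Baire's theorem gives the first assertion.

Let $\psi=1$ and $\delta\le1/j$. Choose $k$ such that $Q$, and hence $Y$, is $\mathcal F_k$-measurable. Choose $n',n''\in F$ and $q$ with $2^k\le n'\le2^kq$ and $2^k(q+1)\le n''$. Put $Q'=Q+2jw_{2^kq}\mathbf 1_Y$. Then $s_n(Q')=s_n(Q)$ for $n\le n'$, and $|s_{n''}(Q')-s_{n'}(Q')|=2j$ on $Y$. Thus $TQ'\ge j$ everywhere, and $\|Q'\|_\varphi$ can be made arbitrarily small.

Consequently, the set of $f\in X$ with $\min_xs_*^{F'}(f)(x)>j$ for some finite $F'\subset F$ is open and dense for each $j$. Apply Baire's theorem again. ∎

*Proof of (i)⇒(iii) in Theorem 3.2.* If $\mathcal W_d(F)=\infty$, the sets $\mathcal H_{k,d}(F)$ have unbounded dimension over $\mathbb F_2$. So Lemma 5.3 applies for every $d\ge256$. Take $d=\lfloor\log\log u\rfloor$ along a sequence of $u$ realizing the lower limit. By (6.1), $\|32P/d\|_\varphi\to0$, and Lemma 6.1 applies. ∎

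*Proof of Theorem 3.4.* For infinitely many $n$, Lemma 5.5 applies to $F\cap[0,2^n)$ with $\theta/2$ in place of $\theta$. By (6.1), $\psi(2^n)n^{-3/4}\|P\|_\varphi\to0$, and Lemma 6.1 applies. ∎

## 7. The estimate for the full sequence

In this section, we prove Theorem 3.3(iii). The idea is that, in most short blocks of digits, the relevant information about the maximizing frequency is nearly independent of the block. Bessel's inequality then gives a gain in that block.

We write $H$ for entropy and $I$ for mutual information. A subscript on $\mathbb P$, $\mathbb E$, $H$ or $I$ denotes conditioning on an event. For subspaces $U,W\subset\mathbb F_2^n$, let $\operatorname{rk}(U,W)$ be the rank of the scalar product on $U\times W$.

### 7.1. Spread random vectors

A random vector in a coset of $W$ is *$\sigma$-spread* if it lies in each affine subspace of codimension $c$ of that coset with probability at most $4\cdot2^{-\sigma c}$. The following use of approximate duality goes back to [BZ].

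**Lemma 7.1.** Let $0<\sigma\le1$, and let $\xi,z$ be independent and $\sigma$-spread in cosets of $U,W$. If $r=\operatorname{rk}(U,W)\ge2^{C'/\sigma}$, where $C'$ is a large absolute constant, then $\mathbb E_\xi|\mathbb E_zg(z)w_\xi(z)|\lesssim r^{-1/4}$ whenever $|g|\le1$.

*Proof.* By two applications of the Cauchy–Schwarz inequality, the fourth power of the left side is at most $\mathbb E(-1)^{(\xi+\xi')\cdot(z+z')}$, where primes denote independent copies. Factoring out the kernels of the pairing, we write this as $\mathbb E(-1)^{a\cdot b}$ with independent $\sigma$-spread $a,b\in\mathbb F_2^r$.

Any law $\mu$ on $\mathbb F_2^r$ is a mixture of the uniform laws on the sets $B_s=\{\mu>s\}$, with weights $\#B_s\,ds$. The levels with $s\,\#B_s<r^{-2}$ have total weight at most $\int_0^1\min\{2^r,r^{-2}/s\}\,ds\lesssim1/r$. At every other level, $\mu$ dominates $r^{-2}$ times the uniform law on $B_s$.

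Suppose that two such level sets, for $a$ and for $b$, had bias at least $1/r$. Apply Lemma 2.2. The affine hulls of $A'$ and $B'$ have orthogonal directions, so one of them has codimension at least $r/2$. This gives $r^{-2}2^{-Cr/\log r}\le4\cdot2^{-\sigma r/2}$, which is false. Hence $\mathbb E(-1)^{a\cdot b}\lesssim1/r$. ∎

### 7.2. The variation estimate

**Proposition 7.2.** Let $t$ and $n\ge2^{t^{27}}$ be powers of two, with $t$ large. Let $y,z,\xi\in\mathbb F_2^n$ and $g\in[-1,1]$ be random variables on a finite probability space, with $y$ uniform. If $(y',\xi')$ is an independent copy of $(y,\xi)$, then
$$\frac1n\sum_{i<n}2^i\,\mathbb E'\big|\mathbb E\big[\mathbf 1\{y_{<i}=y'_{<i}\}(-1)^{y_i}g\,w_{\xi'}(z)\big]\big|\lesssim t^{-1/2}.\tag{7.1}$$

*Proof.* Put
$$m=n/t,\quad\sigma=t^{-4},\quad r_0=2^{t^5},\quad J=t^{25},\quad L_j=t^{4+22(J-j)}r_0\quad(0\le j\le J).$$
Every $L_j$ divides $m$. Divide $y$ into blocks $u_0,\dots,u_{m-1}$ of length $t$, and let $\mathcal V_l$ be the partition generated by $u_0,\dots,u_{l-1}$.

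For increasing partitions $\mathcal L_l$ refining $\mathcal V_l$, define the *cost* to be $\sum_{l<m}H(\mathcal L_l\mid\mathcal L_{l-1}\vee\mathcal V_l)$, with $\mathcal L_{-1}$ trivial. The chain rule and $H(y)=n$ give
$$\sum_{l<m}\big(t-H(u_l\mid\mathcal L_l)\big)\le\operatorname{cost}(\mathcal L).\tag{7.2}$$

**Step 1: partitions.** We use a linear version of the density-restoring partitions of [GPW]. Splitting off a part of relative probability $p$ from an atom adds at most $p\log(4/p)$ to the entropy conditional on that atom.

We construct increasing partitions $\mathcal B_l$ and decreasing random subspaces $W_l$, with $W_{-1}=\mathbb F_2^n$, such that $W_l$ and $z+W_l$ are constant on the atoms of $\mathcal B_l$. Start from $\mathcal B_{l-1}\vee\mathcal V_l$ and $W_{l-1}$. Suppose that, on some atom, $z$ is not $\sigma$-spread in its coset. Split off the event that $z$ lies in an offending affine subspace, and on that event replace $W_l$ by the direction of this subspace.

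The process terminates, and then $z$ is $\sigma$-spread on every atom. Each split adds at most $\sigma$ times the decrease of $\mathbb E\dim W_l$ to the entropy. So $\operatorname{cost}(\mathcal B)\le\sigma n$.

Next we construct partitions $\mathcal T_l^j$ and subspaces $W_l^j$ constant on their atoms. Put $\mathcal T_l^{-1}=\mathcal V_l$ and $W_{-1}^j=\mathbb F_2^n$. Start from $\mathcal T_l^{j-1}\vee\mathcal T_{l-1}^j$ and $W_{l-1}^j$. For each atom $T$ and each subspace $V\subset W_l^j$ of codimension $c$, we require
$$\mathbb P_T\big\{\dim(W_l\cap W_l^j)-\dim(W_l\cap V)\le\sigma c\big\}\le4\cdot2^{-c/L_j}.\tag{7.3}$$
As long as this fails, split off the displayed event and replace $W_l^j$ by $V$ on it. This process also terminates. The partition $\mathcal B_l$ refines $\mathcal T_l^j$, and the same entropy count gives
$$\operatorname{cost}(\mathcal T^j)\le\sum_{i\le j}n/L_i\le2n/L_j.$$

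By the form of the events split off,
$$\dim(W_l\cap W_{l-1}^j)-\dim(W_l\cap W_l^j)\le\sigma(\dim W_{l-1}^j-\dim W_l^j).$$
Hence, for any fixed $j$, refining each $\mathcal B_l$ by $z\bmod W_l^j$ adds at most $\sigma n$ to the cost.

Apply the same constructions to $\xi$. Denote the results by $\mathcal A_l,U_l,\mathcal S_l^j,U_l^j$.

**Step 2: the local quantity.** Let $g_l=g$ where the observed value of $u_l$ has conditional probability at most $2^{1-t}$ given $\mathcal B_l$, and let $g_l=0$ elsewhere. By (7.2) and Pinsker's inequality, the average over $l$ of $\mathbb P(g_l\ne g)$ is $O(1/t)$.

Let $S,T$ be events in one atom of $\mathcal V_l$, where $T$ is a union of atoms of $\mathcal B_l$. Write $b=u_l$ and put
$$D(S,T)=\frac1t\sum_{i<t}2^i\,\mathbb E'_S\big|\mathbb E_T\big[\mathbf 1\{b_{<i}=b'_{<i}\}(-1)^{b_i}g_l\,w_{\xi'}(z)\big]\big|.$$
The truncation ensures that
$$2^i\,\mathbb E_T\big[\mathbf 1\{b_{<i}=b'_{<i}\}|g_l|\big]\le2,\tag{7.4}$$
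so $D\le2$. Up to $O(1/t)$, the left side of (7.1) is the average of $D(v,v)$ over $l$ and the atoms $v$ of $\mathcal V_l$.

Choose $l$ and $v$ uniformly, and then two independent sample points conditioned on $v$. Let $A,S^j$ be the atoms of $\mathcal A_l,\mathcal S_l^j$ containing the first point. Let $B,T^j$ be the atoms of $\mathcal B_l,\mathcal T_l^j$ containing the second. The spaces $U$ are evaluated at the first point and the spaces $W$ at the second. Call $(l,S^j,T^j)$ the *state* of level $j$. By the triangle inequality, it suffices to find $j$ with $\mathbb ED(S^j,T^j)\lesssim t^{-1/2}$.

**Step 3: a bound for the rank.** Let $\rho_j$ be the probability that $\operatorname{rk}(U_l,W_l)<r_0$, given the state of level $j$. When this rank is at least $r_0$, Lemma 7.1, summed over the values of $b'_{<i}$, gives $D(A,B)\lesssim4^tr_0^{-1/4}$. Therefore
$$\rho_j<2/t\quad\Longrightarrow\quad D(S^j,T^j)\lesssim1/t.\tag{7.5}$$
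We claim that
$$\rho_j\ge1/t\quad\Longrightarrow\quad r:=\operatorname{rk}(U_l^j,W_l^j)\le t^5L_j.\tag{7.6}$$

Suppose that this fails at some state, and condition on that state. Put $Z=W_l^j\cap(U_l^j)^\perp$ and $k=2t^4$. Take one copy of $U_l$ and $k$ copies of $W_l$, all independent. Intersect them with $U_l^j$ and $W_l^j$, respectively, to obtain $U'$ and $W'_1,\dots,W'_k$. By Jensen's inequality, all the ranks $\operatorname{rk}(U',W'_i)$ are below $r_0$ with probability at least $t^{-k}$.

Since $Z$ has codimension $r$ in $W_l^j$, the chain $Z+W'_1+\dots+W'_i$ has a step that raises the dimension by at most $r/k=\sigma r/2$. Hence there is a fixed $V$, with $Z\subset V\subset W_l^j$, for which each of the events
$$\dim(W'_1+V)-\dim V\le\sigma r/2,\qquad\operatorname{rk}(U',V)\le kr_0$$
has probability at least $t^{-k}/k$. Note that $kr_0\le\sigma r/2$.

The codimension of $V$ in $W_l^j$ and that of $U_l^j\cap V^\perp$ in $U_l^j$ add up to $r$. Apply (7.3), or its analogue for $\xi$, to the larger one. We get $t^{-k}/k\le4\cdot2^{-t^5/2}$, which is false. This proves (7.6).

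**Step 4: choice of the level.** The sequence $(\rho_j)$ is a martingale in $[0,1]$. Fix $j<J$ with $\mathbb E(\rho_{j+1}-\rho_j)^2\le t^{-25}$. From now on, states $(l,S,T)$ have this level.

Let $\bar{\mathcal B}_l$ be $\mathcal B_l$ refined by $z\bmod W^*$, where $W^*=W_l^j\cap W_l^{j+1}$. Define $U^*$ and $\bar{\mathcal A}_l$ in the same way. Both sequences of partitions have cost at most $3\sigma n$. Call a state *reducible* if some subspace $V$ satisfies
$$H_S(\xi\bmod V^\perp\mid\bar{\mathcal A}_l)+H_T(z\bmod V\mid\bar{\mathcal B}_l)\le h:=3t^{-6}L_j.\tag{7.7}$$
We show that, outside probability $1/t$, every state with $\rho_j\ge2/t$ is reducible.

By Markov's inequality, outside probability $1/t$ such a state gives conditional probability at most $t^{-22}$ to the event $\rho_{j+1}<1/t$. By (7.6) at both levels, the conditional mean of $\operatorname{rk}(U^*,W^*)$ is then at most $2t^{-17}L_j$.

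Let $V$ be the sum of $Z$ and $i$ independent copies of $W^*$, where $i$ is uniform in $[0,t^{11})$. For fresh copies of $W^*$ and $U^*$, telescoping and subadditivity of the rank give
$$\mathbb E[\dim(W^*+V)-\dim V]\le t^{-6}L_j,\qquad\mathbb E\operatorname{rk}(U^*,V)\le2t^{-6}L_j.$$
These quantities bound the means over $V$ of the two entropies in (7.7). So some $V$ satisfies (7.7).

**Step 5: from small entropy to small information.** Call a state *good* if some subspace $V$ satisfies
$$I_S(\xi\bmod V^\perp;u_l\mid\bar{\mathcal A}_l)\le t^{-2},\qquad I_T(z\bmod V;u_l\mid\bar{\mathcal B}_l)\le t^{-2}.\tag{7.8}$$
We claim that a state is reducible but not good with probability $O(1/t)$.

Divide the range of $l$ into windows of length $L=t^{-3}L_j$. In a window starting at $l_0$, consider the following Markov chain, with law $\mathbf P$. It starts from the law of the state given $l=l_0$. From $(S_l,T_l)$, it chooses $u_l$ uniformly. It then chooses $S_{l+1}$ and $T_{l+1}$ independently, with laws $\mathbb P(\cdot\mid S_l,u_l)$ and $\mathbb P(\cdot\mid T_l,u_l)$. A component whose conditioning event is null is deleted. Its entropies and informations are then set to zero, and the pair is not counted as reducible. Put
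$$X_l=\prod_{l_0\le i<l}2^t\,\mathbb P(u_i\mid S_i),\qquad Y_l=\prod_{l_0\le i<l}2^t\,\mathbb P(u_i\mid T_i).$$

Given the digits, $X_l$ and $Y_l$ are independent with mean one. Multiplying the transition probabilities shows that the law of the state given $l$ is the law of $(S_l,T_l)$ under $X_lY_l\mathbf P$. Write $X,Y$ for the values at the end of the window. Under $Y\mathbf P$, given the joint past, $T_l$ evolves as the atom containing a random sample point. In particular,
$$\mathbf E(Y\log Y)=\sum_{l\text{ in the window}}\big(t-H(u_l\mid\mathcal T_l^j)\big).$$
By (7.2), the average of this over the windows is at most $(2n/L_j)(L/m)=2t^{-2}$. The same holds for $X$.

Put $\eta=\mathbf E|X-1|+\mathbf E|Y-1|$. By Pinsker's inequality, its average over the windows is $O(1/t)$. The laws $X\mathbf P$, $Y\mathbf P$ and $X_lY_l\mathbf P$ are all within $\eta$ of $\mathbf P$ in total variation.

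At the first reducible time $\tau$ in the window, if there is one, choose $V$ as in (7.7) and keep it fixed. The partition $\bar{\mathcal B}_{l+1}$ refines $\bar{\mathcal B}_l$ and determines $u_l$. So under $Y\mathbf P$, at each step $l\ge\tau$, the second entropy in (7.7) decreases in conditional mean by at least the second information in (7.8). The expected number of $l\ge\tau$ at which that information exceeds $t^{-2}$ is thus at most $ht^2=3L/t$. The same holds for the first information under $X\mathbf P$.

Passing to $\mathbf P$, and then to $X_lY_l\mathbf P$, we find that the reducible states that are not good have average probability $O(1/t+\eta)$ in the window. The claim follows.

**Step 6: good states.** By (7.2) and Markov's inequality, outside probability $O(1/t)$ both $t-H_S(u_l\mid\bar{\mathcal A}_l)$ and $t-H_T(u_l\mid\bar{\mathcal B}_l)$ are at most $t^{-2}$. Consider a good state with this property. By (7.8),
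$$H_S(b\mid\xi\bmod V^\perp)\ge t-2t^{-2},\qquad H_T(b\mid z\bmod V)\ge t-2t^{-2}.$$
Hence, up to $O(1/t)$ in total variation, $b$ is uniform and independent of $\xi\bmod V^\perp$ on $S$. The same is true for $b$ and $z\bmod V$ on $T$.

In $D(S,T)$, split the inner expectation over the cosets of $V$ containing $z$, and move the modulus inside this sum. The resulting integrand depends on $\xi'$ only through $\xi'\bmod V^\perp$, and it is at most $2$ by (7.4). We may therefore take $b'$ uniform and independent of $\xi'$, with error $O(1/t)$.

Now fix $\xi'$, and put $G=\mathbb E_T[g_lw_{\xi'}(z)\mid z\bmod V,\,b]$, with $G=0$ at null values. After averaging over $b'$, replace the law of $(z\bmod V,b)$ by the product law with $b$ uniform. This costs another $O(1/t)$. What remains is $t^{-1}\sum_{i<t}\mathbb E|d_{i+1}G|$, with martingale differences taken in $b$. Since $|G|\le1$, Bessel's inequality bounds this by $t^{-1/2}$.

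Together with (7.5), Steps 4 and 5, and $D\le2$, this proves (7.1). ∎

### 7.3. The maximal estimate

*Proof of Theorem 3.3(iii).* We may assume that $F=[0,2^n)$, that $n$ is a large power of two, and that $f$ is $\mathcal F_n$-measurable. Let $\|f\|_1\le1$, and take the stopping intervals for $A=8$. Together with the atoms of $\mathcal F_n$ outside $\Omega$, they partition $[0,1)$ into cells.

Let $y$ be uniform, and let $\xi\in F$ maximize $|s_\xi(f)(y)|$. Given $y$, draw $z$ from the cell $I$ of $y$ with density proportional to $|f|$, arbitrarily if $f=0$ there. Put $g=\operatorname{sgn}f(z)\,\langle|f|\rangle_I/16$. For $y'\notin\Omega$ and $i<n$,
$$|d_{i+1}(fw_{\xi'})(y')|=16\cdot2^i\,\big|\mathbb E\big[\mathbf 1\{y_{<i}=y'_{<i}\}(-1)^{y_i}g\,w_{\xi'}(z)\big]\big|.$$
Apply (2.1), Proposition 7.2 with $t$ comparable to $(\log n)^{1/27}$, and Markov's inequality. For $\Lambda=Cn(\log n)^{-1/54}$, we obtain
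$$\lambda\{s_*^F(f)>\Lambda\}\le1/4\qquad(\|f\|_1\le1).\tag{7.9}$$

We finish with Stein's argument [S]. Suppose that $\{s_*^F(f)>\varrho\}$ has measure $p>0$. Let $f'$ be the sum of $\lceil1/p\rceil$ independent random translates of $f$ with random signs. At each point, $s_*^F(f')>\varrho$ with probability at least $(1-1/e)/2>1/4$. By (7.9), $\varrho\le\Lambda\lceil1/p\rceil\|f\|_1$. Hence $\varrho p\le2\Lambda\|f\|_1$. ∎

## 8. Consequences and examples

In this section, we prove Theorem 3.5 and give the example used in Theorem 3.2.

### 8.1. Growth of the partial sums

*Proof of Theorem 3.5.* Fix $A\ge\|f\|_1$, and put $b_I=(f-\langle f\rangle_I)\mathbf 1_I$ for the stopping intervals. The function $f-\sum b_I$ is bounded, so its partial sums converge almost everywhere.

Let $n=2^i$ and $N<2^n$. The functions $b_I$ with $k_I\ge n$ contribute nothing to $s_N$. Those with $k_I\le n/i$ contribute $O(An/i)$ off $\Omega$, by (2.3). Let $b^{(i)}$ be the sum of the others. Theorem 3.3(iii) gives
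$$\sum_i\lambda\Big\{\sup_{N<2^n}|s_N(b^{(i)})|>n\,i^{-1/60}\Big\}\lesssim\sum_ii^{-1/540}\|b^{(i)}\|_1\le\sum_I\|b_I\|_1\sum_{i:\,2^i>k_I}(k_I2^{-i})^{1/540}<\infty.$$
The Borel–Cantelli lemma proves the assertion almost everywhere off $\Omega$. Now let $A\to\infty$. ∎

### 8.2. A convergent example

**Example 8.1.** Let
$$a_t=2^{t^2}\sum_{i<t}4^i,\qquad\nu_t=2^{4t^2}+a_t,\qquad F=\{\nu_t:t\ge1\}.$$
Then $\mathcal W_K(F)=\infty$ for every $K$, but $s_{\nu_t}(f)\to f$ almost everywhere for every $f\in L\log\log L$.

*Proof.* We have $a_t<2^{(t+1)^2}$ and $V(a_t)=2t$. For $T>K$, the indices with $T\le t<2T$ give $T$ distinct elements of $\mathcal H_{4T^2,K}(F)$. This proves the first assertion.

The Walsh polynomials are dense in $L\log\log L$. By Banach's principle, it suffices to prove that $s_*^F(f)<\infty$ almost everywhere for each $f\ge0$ in this space. Splitting $f$ by its values, write $f=\sum_{j\ge1}f_j$, where $0\le f_j\le2^{2^j}$ and $h=\sum jf_j\in L_1$. By (2.2),
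$$s_{\nu_t}(f)=E_{4t^2}f+r_{4t^2}\sum_js_{a_t}(g_{t,j}),\qquad g_{t,j}=E_{(t+1)^2}(f_jr_{4t^2}).$$

Put $m_{t,j}=E_{t^2}f_j$ and $b_{t,j}=\max\{2m_{t,j},j^{-3}\}$, and note that $|g_{t,j}|\le m_{t+1,j}$. Write
$$g_{t,j}=b_{t,j}u_{t,j}+v_{t,j},\qquad v_{t,j}=g_{t,j}\mathbf 1\{m_{t+1,j}\ge b_{t,j}\}.$$
The operator $s_{a_t}$ commutes with multiplication by $\mathcal F_{t^2}$-measurable functions.

For the first part, $|u_{t,j}|\le1$ and $u_{t,j}^2\le j^3g_{t,j}^2/m_{t+1,j}$, with $0/0=0$. The conditional Cauchy–Schwarz inequality and the inequality $s^2\le(1+s)\ln(1+s)+(1-s)\ln(1-s)$ give
$$\sum_t\|u_{t,j}\|_2^2\le j^3\sum_l\int\frac{(d_{l+1}f_j)^2}{E_lf_j}\le2j^3\int f_j\ln\frac{f_j}{\|f_j\|_1}\le C_f\,j^32^j.$$
By (2.4) with $p=2j$, we have $\lambda\{|s_{a_t}(u_{t,j})|>4j\}\le4^{-j}\|u_{t,j}\|_2^2$. This is summable over $(t,j)$. So at almost every point, $|s_{a_t}(u_{t,j})|\le4j$ for all but finitely many pairs. Since $\sum_jjb_{t,j}\lesssim M(h)+1$, the first part contributes a sequence that is bounded in $t$ almost everywhere.

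For the second part, fix $A\ge1$ and put $v'_{t,j}=v_{t,j}\mathbf 1\{m_{t,j}\le A\}$. Define $\Phi$ by $\Phi(0)=\Phi'(0)=0$ and $\Phi''(s)=s^{-1}\mathbf 1\{j^{-3}/2\le s\le2A\}$. If $0\le x\le A$ and $y\ge b=\max\{2x,j^{-3}\}$, then
$$\Phi(y)-\Phi(x)-\Phi'(x)(y-x)\ge\int_{b/2}^{3b/4}\frac{y-s}{s}\,ds\ge\frac y{10}.$$
The left side is nonnegative for all $x,y\ge0$. Applying this along the martingale $(m_{t,j})_t$, we obtain
$$\sum_t\|v'_{t,j}\|_1\le10\int\Phi(f_j)\le10\ln(4Aj^3)\,\|f_j\|_1.$$
The right side is summable in $j$. By (2.4) and the Borel–Cantelli lemma, $s_{a_t}(\sum_jv'_{t,j})$ is bounded in $t$ almost everywhere. On $\{M(f)\le A\}$ it equals $s_{a_t}(\sum_jv_{t,j})$. Letting $A\to\infty$ completes the proof. ∎
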